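\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\O{{\cal O}}
\def\Na{{\cal N}}
\def\Ba{{\cal B}}
\def\Td{{\rm Td}}
\def\ch{{\rm ch}}
\def\Tt{\widetilde{\rm Td}}
\def\vp{\varepsilon}
\def\df{{\mathfrak d}}
\def\bp{\noindent{\bf Proof.}\hspace{2mm}}
\def\qe{\hfill$\Box$\bigskip}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The Bismut--Lebeau Immersion Formula\\ without a K\"ahler Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract}\hspace{2mm}
We prove the Bismut--Lebeau formula for Quillen metrics for every embedding $j:Y\to X$ of compact complex manifolds and for arbitrary Hermitian metrics. The formula has the same terms as in the K\"ahler case, including the $R$-genus, once each Quillen metric is corrected by a canonical local integral. This correction does not involve the embedding, and it vanishes for K\"ahler metrics.

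\noindent{\bf 2020 Mathematics Subject Classification 58J52, 32L10, 53C55}}

\section{Introduction}

Let $X$ be a compact complex manifold with a Hermitian metric $g$, and let $(E,h)$ be a holomorphic Hermitian vector bundle over $X$. The line
$$\lambda(E)=\bigotimes_q\big(\det H^q(X,E)\big)^{(-1)^{q+1}}$$
carries the Quillen metric $\|\cdot\|_Q$, which is built from the $L^2$-metric and the Ray--Singer torsion of the Dolbeault Laplacian. We use the normalizations of [BL] and write $dd^c=\bar\partial\partial/2\pi i$. Characteristic forms are those of the Chern connections, and a tilde denotes a Bott--Chern class.

Let $j:Y\to X$ be a closed complex submanifold of positive codimension, with normal bundle $N$. Let $\eta$ be a holomorphic vector bundle over $Y$, and let
\begin{equation}
(\xi,v):\quad 0\to\xi_m\to\cdots\to\xi_0
\end{equation}
be a resolution of $j_*\eta$ by holomorphic vector bundles. We allow $Y=\emptyset$. Put $\lambda(\xi)=\bigotimes_i\lambda(\xi_i)^{(-1)^i}$. The quasi-isomorphism $j^*$ defines a nonzero element
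$$\sigma\in\lambda(\eta)^{-1}\otimes\lambda(\xi).$$

Choose Hermitian metrics on $TX$, $TY$, $N$ and $\eta$. Choose metrics on the $\xi_i$ satisfying Bismut's assumption (A), which says that the canonical isomorphism of the homology of $\xi|_Y$ with $\Lambda N^*\otimes\eta$ is an isometry. Such metrics always exist ([Bis2, Sect.1]). The Bott--Chern current $T(\xi)$ of [BGS2] and the Bott--Chern class $\Tt_{Y/X}$ of the normal sequence satisfy
\begin{equation}\label{ddc}
\begin{split}
dd^cT(\xi)&=\Td^{-1}(N)\ch(\eta)\delta_Y-\ch(\xi),\\
dd^c\Tt_{Y/X}&=\Td(TX)|_Y-\Td(TY)\Td(N).
\end{split}
\end{equation}
Let $R$ be the additive genus of Gillet and Soul\'e, attached to the series
$\sum_{k\ {\rm odd}}\big(2\zeta'(-k)+\zeta(-k)(1+\cdots+\frac1k)\big)x^k/k!$. Set
\begin{equation}
\begin{split}
\Ba(\xi)=&-\int_X\Td(TX)T(\xi)+\int_Y\Td^{-1}(N)\ch(\eta)\Tt_{Y/X}\\
&-\int_Y\Td(TY)R(N)\ch(\eta).
\end{split}
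\end{equation}

\bigskip
Bismut and Lebeau proved in [BL, Theorem 0.1] that
\begin{equation}\label{BL}
\log\|\sigma\|_Q^2=\Ba(\xi)
\end{equation}
when $g$ is K\"ahler and $TY$, $N$ have the induced metrics. This is the main analytic ingredient of the arithmetic Riemann--Roch theorem ([GS]). For two K\"ahler metrics $g,g'$ and two metrics $h,h'$ on $E$, the anomaly formula of Bismut, Gillet and Soul\'e ([BGS1]) states that Quillen metrics obey
\begin{equation}\label{anom}
\log\frac{\|\cdot\|^2_{g',h'}}{\|\cdot\|^2_{g,h}}
=\int_X\Big(\Tt(g,g')\ch(E,h)+\Td(TX,g')\widetilde{\ch}(h,h')\Big).
\end{equation}

Both sides of (\ref{BL}) make sense on every compact complex manifold, but its proof depends on local index theory. For Hermitian metrics, Bismut obtained a local index theorem when the fundamental form is $\partial\bar\partial$-closed ([Bis1]). In general the pointwise supertraces need not converge. The Riemann--Roch--Grothendieck theorem in Bott--Chern cohomology was freed of the K\"ahler assumption in [Bis4] and [BSW] by hypoelliptic methods. Feng ([F]) carried out the localization of [BL] on an arbitrary Hermitian manifold at the level of cohomology, extending a theorem of [Bis3] on holomorphic vector fields. These results do not compute the norm of $\sigma$. The absence of even an exact anomaly formula in the Hermitian case is noted in [Be, Sect.1.2].

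By a {\bf local form} we mean a real form of top degree which, in all holomorphic coordinates and frames, is one and the same smooth function of a finite jet of the metrics. We first fix a normalization.

\bigskip
{\bf Proposition 1.1} {\it For each dimension and rank there is a local form $p(g,h)$ such that $P(E)=\int_Xp(g,h)$ vanishes when $g$ is K\"ahler, and such that the metrics
$$\|\cdot\|^2=e^{-P(E)}\|\cdot\|_Q^2$$
satisfy {\rm(\ref{anom})} for all Hermitian metrics on all compact complex manifolds. These two properties determine $P$, and $P$ is additive for orthogonal direct sums.}

\bigskip
Our main result is the following.

\bigskip
{\bf Theorem 1.2} {\it Let $X$ be any compact complex manifold. For all $Y,\eta,\xi$ and all Hermitian metrics as above,
\begin{equation}
\log\|\sigma\|^2=\Ba(\xi).
\end{equation}
Equivalently, the ordinary Quillen metrics satisfy}
$$\log\|\sigma\|_Q^2=\Ba(\xi)+\sum_i(-1)^iP(\xi_i)-P(\eta).$$

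For example, let $V$ be a holomorphic vector field whose zero set $Y$ is finite and nondegenerate. Then $(\Lambda T^*X\otimes E,i(V))$ resolves $j_*(E|_Y)$, and $\sigma$ is the determinant of the isomorphism in [F, Theorem 1.1]. Give $N$ the metric for which $dV:N\to TX|_Y$ is unitary. Property (T4) in Section 2 then yields:

\bigskip
{\bf Corollary 1.3} {\it If $\tilde e(V)$ denotes the Euler--Green current of the section $V$ of $(TX,g)$, then}
$$\log\|\sigma\|^2=-\int_X\ch(E)\,\tilde e(V)+{\rm rk}(E)\sum_{y\in Y}\log|\det dV_y|.$$

We use (\ref{BL}) and (\ref{anom}) in the K\"ahler case as inputs, and we compute no local index density. In particular we obtain no closed formula for $p$. The proof shows that $\log\|\sigma\|^2-\Ba(\xi)$ is the integral of {\it some} local expression on $Y$ in two basic situations. Gelfand--Fuks cohomology reduces it to a Chern number, which vanishes by (\ref{BL}). The general case follows by deformation to the normal cone, a tool used for related purposes in [BGS3], [Bo] and [BFL].

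Two points make the locality accessible. First, the small eigenvalues are compared through exact chain maps in both directions. So the limit operator on $Y$, whose identification requires the Bismut connection in [F], never has to be computed. Second, the heat kernel depends holomorphically on the metric, with bounds that are uniform for large time. This replaces the cancellations of local index theory.

\section{Local forms and the corrected Quillen metric}

We proceed in three steps. Part {\bf a)} classifies the local forms whose integrals do not depend on the metrics. Part {\bf b)} proves Proposition 1.1. Part {\bf c)} introduces the defect of the immersion formula.

\bigskip
\noindent{\bf a) The bicomplex of natural forms}

\bigskip
Fix a dimension $n$ and ranks $r_1,\ldots,r_k$. Consider Hermitian metrics $g,h_1,\ldots,h_k$ on an $n$-dimensional complex manifold and on holomorphic bundles of these ranks. Let $\Na^{a,b}$ be the space of real $a$-forms which depend smoothly on a finite jet of the metrics, are alternating and multilinear in finite jets of $b$ variations of the metrics, and are invariant under holomorphic changes of coordinates and frames. These are the invariant forms on the bundle $J$ of infinite jets of metrics. The differential of $J$ is $d_H+d_V$, where $d_H$ is the exterior derivative on the manifold and $d_V$ is the variation. Local forms are the elements of $\Na^{2n,0}$.

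Define $\Na'$ in the same way, replacing $g$ by a metric of positive curvature on an additional line bundle $L$. Taking for $g$ the K\"ahler metric given by this curvature defines a morphism $\Na\to\Na'$.

\bigskip
{\bf Lemma 2.1} {\it Let $\alpha\in\Na^{a,b}$ with $b\geq1$. Suppose that $a<2n$ and $d_H\alpha=0$, or that $a=2n$ and $\int\alpha=0$ for all variations with small compact support. Then $\alpha\in d_H\Na^{a-1,b}$. The same holds in $\Na'$.}

\bigskip
\bp This is the covariant algebraic Poincar\'e lemma of [Wa]; we recall the argument. Write $\alpha$ in terms of symmetrized covariant derivatives of the first variation, using the Levi-Civita and Chern connections. On the terms of highest order, $d_H$ is the Koszul differential of $ST^*\otimes\Lambda T^*$, where $T^*$ is the real cotangent space. This complex has a canonical contraction onto $S^0T^*\otimes\Lambda^{2n}T^*$. Subtracting natural $d_H$-exact forms, we lower the order until we reach $0$ if $a<2n$, or an expression of order zero if $a=2n$. The latter vanishes by the hypothesis on integrals. Finally, antisymmetrize the primitive in the variations.\qe

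Call the component of horizontal degree $2n$ of a form its {\it leading component}. Successive applications of Lemma 2.1 give two facts, in $\Na$ and in $\Na'$.
\begin{itemize}
\item[(F1)] If $\alpha$ has horizontal degree $2n$ and $d_V\alpha$ integrates to zero, then $\alpha$ is the leading component of a closed form.
\item[(F2)] A closed form of degree $2n+1$ whose leading component integrates to zero is exact.
\end{itemize}
The vanishing of these integrals can be tested on compact manifolds. Indeed every germ of metrics occurs on $\P^n$. For a K\"ahler germ, glue a potential $|z|^2+O(|z|^3)$ to the Fubini--Study potential in a small ball.

\bigskip
{\bf Lemma 2.2} {\it The map $H^\cdot(\Na)\to H^\cdot(\Na')$ is injective. The spaces $H^{2n}(\Na)$ and $H^{2n}(\Na')$ are spanned by Chern--Weil forms of the tautological bundles.}

\bigskip
\bp Let $\mathfrak g$ be the Lie algebra of formal holomorphic vector fields on $\C^n$, extended by $\bigoplus_i\mathfrak{gl}_{r_i}[[z]]$. Let $K=U(n)\times\prod_iU(r_i)$. An infinite jet of metrics has formal coordinates and frames, unique up to $K$, in which
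$$h_i|_{\bar z=0}=1,\qquad \sum_az^ag_{a\bar b}|_{\bar z=0}=z^b.$$
The coordinates are the exponential coordinates of the holomorphic coframe $\sum_ag_{a\bar b}|_{\bar z=0}\,dz^a$. The jets satisfying these equations form a linear $K$-space ${\cal S}$, whose origin is the flat jet.

Thus $J$ is the quotient by $K$ of the product of ${\cal S}$ with the bundle of formal coordinates and frames. The invariant forms on the latter bundle are the continuous cochains of the real Lie algebra $\mathfrak g_{\bf R}$. Hence $\Na$ is the complex of $K$-basic elements in $C^\cdot(\mathfrak g_{\bf R})\otimes\Omega^\cdot({\cal S})$. Contracting ${\cal S}$ gives
$$H^\cdot(\Na)=H^\cdot(\mathfrak g_{\bf R},K).$$
Bochner's normal form $|z|^2+O(z^2\bar z^2)$ for the potential gives in the same way $H^\cdot(\Na')=H^\cdot(\mathfrak g'_{\bf R},K\times U(1))$, where $\mathfrak g'=\mathfrak g\ltimes\C[[z]]$. Our map is induced by the projection $\mathfrak g'\to\mathfrak g$. This projection has a section compatible with the compact groups, so the map is injective.

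Let $\mathfrak l=\mathfrak{gl}_n\oplus\bigoplus_i\mathfrak{gl}_{r_i}$. By the theorem of Gelfand and Fuks, in Khoroshkin's version with formal gauge transformations ([K, Theorems 2.1.8, 2.1.9]), the Chern--Weil map identifies $H^\cdot(\mathfrak g,\mathfrak l)$ with the invariant polynomials on $\mathfrak l$ modulo those of degree $>n$. Now $\mathfrak g_{\bf R}\otimes\C=\mathfrak g\oplus\bar{\mathfrak g}$. By the K\"unneth formula, the map from the Weil algebra
$$W(\mathfrak l\oplus\bar{\mathfrak l})\to C^\cdot(\mathfrak g\oplus\bar{\mathfrak g})$$
is an isomorphism on $(\mathfrak l\oplus\bar{\mathfrak l})$-basic cohomology in degrees $\leq2n+1$. Comparing the Hochschild--Serre spectral sequences of this reductive subalgebra, we see that it is an isomorphism on $K$-basic cohomology in degrees $\leq2n$. The $K$-basic cohomology of the Weil algebra is the ring of invariant polynomials of $K$. The same argument applies to $\mathfrak g'$.\qe

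The next statement belongs to a line of results going back to Gilkey (cf. [G]). For K\"ahler metrics without auxiliary bundles see [AH]. For the relation between anomalies and formal vector fields see [FP] and [Wi].

\bigskip
{\bf Corollary 2.3} {\it Let $q$ be an element of $\Na^{2n,0}$ or of $\Na'^{\,2n,0}$ whose integrals over compact manifolds do not depend on the metrics. Then $q$ is a polynomial in Chern forms plus $d_H$ of a natural form. If moreover $q\in\Na^{2n,0}$ and its integrals over projective manifolds vanish, then all its integrals over compact manifolds vanish.}

\bigskip
\bp The first assertion follows from (F1) and Lemma 2.2 by taking leading components. For the second, recall that the Chern numbers of a manifold with vector bundles of given ranks are linearly independent on products of projective spaces with sums of line bundles.\qe

\noindent{\bf b) The proof of Proposition 1.1}

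\bigskip
Let $(C,d)$ be an elliptic complex with Laplacian $\Delta$ and degree operator ${\sf N}$. Its Quillen metric is
\begin{equation}
\|\cdot\|^2_Q=|\cdot|^2_{L^2}\exp\zeta_C'(0),\qquad \zeta_C(z)={\rm Tr_s}\big[{\sf N}\Delta^{-z}|_{(\ker\Delta)^\perp}\big].
\end{equation}
Suppose that the Hermitian product varies, with logarithmic derivative the bundle endomorphism $\dot G$. The Ray--Singer variation formula says that the derivative of $\log\|\cdot\|_Q^2$ is minus the constant term of ${\rm Tr_s}[\dot Ge^{-u\Delta}]$ as $u\to0$. It requires no K\"ahler condition (cf. [BGS1]). This constant term is the integral of a local heat coefficient.

Apply this to the Dolbeault complex, and subtract the infinitesimal form of the right side of (\ref{anom}). We get $\alpha\in\Na^{2n,1}$. On a compact manifold, $\int\alpha$ is an exact $1$-form on the space of metrics, so $d_V\alpha$ integrates to zero. By (F1), $\alpha$ is the leading component of a closed form $\hat\alpha$. By (\ref{anom}) for K\"ahler metrics and (F2), the image of $\hat\alpha$ in $\Na'$ is exact. By Lemma 2.2, $\hat\alpha$ is exact. Therefore
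$$\alpha=d_Vp+d_H\beta,\qquad p\in\Na^{2n,0},$$
and $e^{-\int p}\|\cdot\|_Q^2$ satisfies (\ref{anom}).

The integral of $p$ is constant as $h$ varies and $g$ ranges over the K\"ahler metrics. Apply Corollary 2.3 in $\Na'$. Locally, a K\"ahler metric with form $\omega$ determines the Hermitian line bundle $L$ up to isomorphism. So on every compact K\"ahler manifold, $\int p$ is the integral of a fixed polynomial in $[\omega]$ and the Chern classes of $TX$ and $E$. It is unchanged when $\omega$ is rescaled, so we may put $[\omega]=0$ in this polynomial. Subtracting the resulting Chern--Weil form from $p$ gives both required properties.

The difference of two choices of $P$ is independent of the metrics and vanishes on projective manifolds. So does $P(E\oplus E')-P(E)-P(E')$. Both are zero by Corollary 2.3.\qe

\noindent{\bf c) The defect of a resolution}

\bigskip
Besides (\ref{ddc}), we use the following properties of $T(\xi)$, valid on all complex manifolds ([BGS2, Sect.2], [BGS3, Sect.2, Sect.3]). Equalities are taken modulo $\partial$- and $\bar\partial$-exact currents.
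\begin{itemize}
\item[(T1)] Its wave front set is conormal to $Y$, and it commutes with restriction to submanifolds transverse to $Y$.
\item[(T2)] It is additive for orthogonal sums, it vanishes for an isometric isomorphism $E\to E$, and $T(\xi\otimes E)=T(\xi)\ch(E)$.
\item[(T3)] A change of metrics changes it by the Bott--Chern class of the right side of the first equation in (\ref{ddc}).
\item[(T4)] For the Koszul complex of a transverse section $s$ of a Hermitian bundle $Q$, it equals $\Td^{-1}(Q)\tilde e(s)$. The Euler--Green current $\tilde e(s)$ is a locally integrable form, given by a universal expression in $s$ and the metric, connection and curvature of $Q$. In rank one it is $\log|s|^2$.
\end{itemize}

{\bf Definition 2.4} {\it The defect of $\xi$ is $\df(\xi)=\log\|\sigma\|^2-\Ba(\xi)$.}

\bigskip
By Proposition 1.1, (T3) and integration by parts in (\ref{ddc}), $\df(\xi)$ does not depend on any of the metrics. It is additive for direct sums. It vanishes when $X$ is K\"ahler, by (\ref{BL}).

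The total complex $C=(\Omega^{0,\cdot}(X,\xi),\bar\partial+v)$ defines a second Quillen metric $\|\cdot\|_C$ on $\lambda(\xi)$. Here $\Omega^{0,q}(X,\xi_i)$ has degree $q-i$.

\bigskip
{\bf Lemma 2.5} {\it The number $\log(\|\cdot\|_C^2/\|\cdot\|_Q^2)$ is the integral over $X$ of a local form in the metrics and $v$.}

\bigskip
\bp Let $\|\cdot\|_a$ be the Quillen metric on $\lambda(\xi)$ defined by $\bar\partial+av$, for $0\leq a\leq1$. We first check that it is continuous at $a=0$.

Let $H=\ker\Delta_0$, and let $\Pi_a$ be the spectral projection of $\Delta_a$ for a small fixed interval about $0$. Then $\|\cdot\|_a$ is the metric defined by the $L^2$-product on the complex ${\rm im}\,\Pi_a$, times a factor continuous in $a$. By the homological perturbation lemma, the finite sum $\iota_a=\sum_k(-a\bar\partial^*\Delta_0^{-1}v)^k$ is a filtered chain map from $H$, with a suitable differential, to $(C,\bar\partial+av)$. On the associated graded complexes it is the inclusion. So it induces the canonical identification of determinant lines. Since $\Pi_a\iota_a$ tends to the identity of $H$, continuity follows.

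For $a>0$, conjugation by $a^i$ on $\xi_i$ turns a change of $a$ into a change of metrics, and multiplies $\lambda(\xi)$ by a fixed power of $a$. The variation formula gives $a\partial_a\log\|\cdot\|_a^2=c+\int_Xb_a$, where $b_a$ is a local form polynomial in $a$. Continuity forces $c=-\int_Xb_0$. The required form is $\int_0^1(b_a-b_0)\,da/a$.\qe

\section{The locality of the defect}

Part {\bf a)} describes two basic situations and a deformation of their metrics, and states Theorem 3.1. Part {\bf b)} contains heat kernel estimates. Parts {\bf c)} and {\bf d)} treat large and small times. Throughout, $n=\dim X$ and $l=\dim Y$.

\bigskip
\noindent{\bf a) Two basic situations and their model}

\bigskip
{\bf (I)} $Y$ is a smooth divisor, $s$ is the canonical section of $L=\O(Y)$, and $E$ is a bundle on $X$. We take
$$\xi=(E\otimes L^{-1}\stackrel{s}{\to}E),\qquad\eta=E|_Y.$$
The {\it background metrics} are metrics on $TX$ and $E$, and a metric $|\cdot|_0$ on $L$ for which $ds:N\to L|_Y$ is unitary. A {\it chart at $y\in Y$} consists of holomorphic coordinates centered at $y$ with $Y=\{w_n=0\}$, and a holomorphic frame of $E$, both unitary at $y$. We trivialize $L$ by $s/w_n$.

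\medskip
{\bf (II)} $X=\P(N\oplus\O)$, with projection $\pi$, and $Y=\P(\O)$. Let $Q=\pi^*(N\oplus\O)/\O(-1)$, and let $s$ be the image of $(0,1)$ in $Q$. We take
$$\xi=(\Lambda Q^*\otimes\pi^*\eta,\ i(s)).$$
The background metrics are metrics on $TY$, $N$ and $\eta$. They induce metrics on $Q$ and $\O(1)$. A chart at $y$ consists of holomorphic coordinates on $Y$ centered at $y$ and holomorphic frames of $N$ and $\eta$, all unitary at $y$.

\medskip
A {\it system of charts} is a choice $y\mapsto\phi_y$ obtained from finitely many continuous families over compact sets by a Borel partition of $Y$.

\bigskip
{\bf Theorem 3.1} {\it Fix one of the two situations, the dimensions and the ranks. There is a polynomial $q$ in a finite jet of the background metrics such that
$$\df(\xi)=\int_Yq(\phi_y)\,d\upsilon_Y(y)$$
for all data and all systems of charts. Here $q(\phi_y)$ is the value of $q$ on the jet at $y$ in the chart $\phi_y$.}

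\bigskip
Since $\df(\xi)$ is independent of the metrics, we may compute it with metrics depending on a small $\vp>0$. In both cases multiply the metric of $TY$ by $\vp^{-2}$. In (I), do the same on $TX$, and define a metric on $L$ by
$$|s|_\vp^2=f(|s|_0^2/\vp^2).$$
Here $f$ is smooth, positive on $(0,\infty)$, equal to $x$ near $0$, and equal to $1$ for $x\geq1$. In (II), give $X$ the fundamental form $\vp^{-2}\pi^*\omega_Y+c_1(\O(1))$. In both cases give $N$ the metric for which $ds$ is unitary. These data have uniformly bounded geometry and uniformly polynomial volume growth, and the total volume is $O(\vp^{-2n})$. Distances refer to these metrics unless we say otherwise.

The {\it model} is the product $\C^l\times F$. Its complex is the tensor product of a flat Dolbeault complex on $\C^l$ with a total Koszul complex $C_F$. In (I), $F=\C$ is flat, $s=z$ and $|s|^2=f(|z|^2)$. In (II), $F=\P^{n-l}$ with its standard metrics.

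Take a chart and substitute $\vp w$ for its coordinates $w$. In (I), rescale the frame of $L$ so that $s=w_n$ again. The differential $d=\bar\partial+v$ then becomes {\it exactly} that of the model. The Hermitian product becomes $\langle G\cdot,\cdot\rangle$, where $G$ is a bundle endomorphism. Let $1\leq r\ll\vp^{-1}$. Taylor's formula gives, for each $k$, on the set $|w|\leq r$,
\begin{equation}\label{taylor}
G=1+\sum_im_iH_i+O((\vp r)^k),\qquad H_i=O(\vp r).
\end{equation}
Here the $m_i$ are monomials in the jet of the background metrics, taken from a finite list independent of $\vp$. The endomorphisms $H_i$ depend on $\vp$ but not on the data. The estimates hold with all derivatives.

Let $C'=\Omega^{0,\cdot}(Y,\eta)$, with Laplacian $\Delta'$. We have the chain map $j^*:C\to C'$, and a chain map $\gamma$ from $C'$ to the distribution sections of $C$. In (II), $\gamma=\pi^*$. In (I), $\gamma$ is multiplication by the residue current $\pm\bar\partial(1/s)$, with values in $E\otimes L^{-1}$. Since $d(1/s)=\bar\partial(1/s)\pm1$, we can choose the sign so that $\gamma(1)$ is cohomologous to $1$ in $C_F$. In every rescaled chart, $j^*$ and $\gamma$ are those of the model.

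In (I) we also use the complex $\xi''=(E\stackrel{1}{\to}E)$. Its total Laplacian satisfies $\Delta''\geq1$. The complexes $\xi$ and $\xi''$ are holomorphically and isometrically isomorphic at distance $\geq2$ from $Y$.

\bigskip
{\bf Lemma 3.2} {\it Zero is isolated in the spectrum of the Laplacian of $C_F$. The kernel is spanned by an element $\beta$ of degree $0$ with $j^*\beta=1$, and $\beta$ is the harmonic projection of $\gamma(1)$.}

\bigskip
\bp In (II) this is Hodge theory. In (I) the Laplacian is $\geq1$ outside the unit disc, so its essential spectrum lies in $[1,\infty)$. Let $\chi$ vanish near $0$ and equal $1$ near infinity. Then $1-[d,\chi s^{-1}]$ is a compactly supported operator of order zero. So the $L^2$-cohomology equals the smooth cohomology, which $j^*$ identifies with $\C$.\qe

We multiply the Hermitian product of $C'$ by the universal constant for which $\alpha\mapsto\alpha\otimes\beta$ is an isometry in the model. This changes the logarithm of the norm of $\sigma$ by a constant times $\chi(Y,\eta)$, which is the integral of a local form.

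\bigskip
\noindent{\bf b) Heat kernels for complex perturbations of the metric}

\bigskip
Consider any of the complexes above, on $X$, on $Y$ or on a model. Let $G$ be a degree preserving bundle endomorphism, {\it not necessarily Hermitian}. Assume that $|G-1|\leq c_0$ for a small universal constant $c_0$, and that all derivatives of $G$ are bounded. Set
$$\Delta_G=L_1+L_2,\qquad L_1=G^{-1}d^*Gd,\qquad L_2=dG^{-1}d^*G.$$
If $G$ is Hermitian, this is the Laplacian of the product $\langle G\cdot,\cdot\rangle$. Let $k_u(x,x')$ be the kernel of $e^{-u\Delta_G}$. Define the density
\begin{equation}
\theta_t(x)=\frac{d}{dz}\Big|_{z=0}\frac1{\Gamma(z)}\int_0^tu^{z-1}{\rm tr_s}[{\sf N}k_u(x,x)]\,du.
\end{equation}

{\bf Lemma 3.3} {\it The following hold, with constants depending only on the bounds for the geometry and for $G$. Statements about $k_u$ apply also to each of its derivatives in $x,x'$.

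{\rm(i)} $|k_u(x,x')|\leq C(1+u^{-m})e^{-c\,{\rm dist}(x,x')/\sqrt u}$ for all $u>0$.

{\rm(ii)} If two such operators agree on a ball of radius $r\geq1$, their kernels differ by at most $Cr^mue^{-cr/\sqrt u}$ on the concentric ball of radius $r/2$.

{\rm(iii)} If $G$ depends holomorphically on finitely many parameters, so do $k_u$ and $\theta_t$. Moreover $|\theta_t|\leq C(1+\log t)$ for $t\geq1$.}

\bigskip
\bp Let $\lambda\neq0$ and $|\arg\lambda|\leq3\pi/4$. On the domain of $d$ consider the form $\langle Gda,db\rangle+\lambda\langle Ga,b\rangle$. For $b=a$ its modulus is at least $c(\|da\|^2+|\lambda|\|a\|^2)$. This remains true after conjugation by $e^\varphi$, where $\varphi$ is bounded and $|\nabla\varphi|\leq c'|\lambda|^{1/2}$ with $c'$ small. By the Lax--Milgram theorem, $\lambda(\lambda+L_1)^{-1}$ is uniformly bounded on these weighted $L^2$-spaces. Replacing $(d,G)$ by $(d^*,G^{-1})$ gives the same bound for $GL_2G^{-1}$, hence for $L_2$. Since $L_1L_2=L_2L_1=0$,
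$$\lambda(\lambda+\Delta_G)^{-1}=\lambda(\lambda+L_1)^{-1}\cdot\lambda(\lambda+L_2)^{-1}.$$
Integrate over a contour on which $|\lambda|\geq1/u$. We find that each $(u\Delta_G)^ke^{-u\Delta_G}$ is bounded, uniformly in $u$, for the weights with $|\nabla\varphi|\leq c'/\sqrt u$. Interior elliptic estimates in both variables, on balls of radius comparable to $\min(1,\sqrt u)$, give (i).

Duhamel's formula with a cutoff function equal to $1$ on the ball of radius $3r/4$, together with (i), gives (ii).

The resolvent is holomorphic in the parameters, hence so is $k_u$. The principal symbol of $\Delta_G$ has its spectrum in a small sector about the positive axis. So the usual parametrix (cf. [G]) gives an expansion of $k_u(x,x)$ as $u\to0$ which is uniform and holomorphic in the parameters. This controls $\theta_1$, and (i) controls $\theta_t-\theta_1$.\qe

\noindent{\bf c) Large times}

\bigskip
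Put $\mu=\sqrt\vp$ and $\tau=|\log\vp|^2$, and consider the chain maps
$$A=j^*e^{-\tau\Delta}:C\to C',\qquad B=e^{-\tau\Delta}\gamma:C'\to C.$$

{\bf Lemma 3.4} {\it For small $\vp$, the $L^2$ operator norms satisfy}
$$\|A\|,\|B\|\leq1+\mu,\qquad\|BA-e^{-2\tau\Delta}\|\leq\mu,\qquad\|AB-e^{-2\tau\Delta'}\|\leq\mu.$$

\bp We estimate the kernels of the four operators
\begin{equation}\label{four}
AA^*-e^{-2\tau\Delta'},\quad B^*B-e^{-2\tau\Delta'},\quad AB-e^{-2\tau\Delta'},\quad BA-e^{-2\tau\Delta}.
\end{equation}
In the model the heat operator is a tensor product. By Lemma 3.2, these kernels are then $O(e^{-c\tau})=O(\vp^\infty)$.

Let $r=|\log\vp|^3$. By Lemma 3.3(i), the actual kernels are $O(\vp^\infty)$ at pairs of points at distance $\geq r$. In (I), the last kernel is also $O(\vp^\infty)$ at distance $\geq4r$ from $Y$. For $BA$ this follows from (i). For $e^{-2\tau\Delta}$ it follows from (ii) and $\Delta''\geq1$.

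Each remaining pair of points lies in the region $|w|\leq Cr$ of a rescaled chart. Cut off $G-1$ outside a larger region of this kind. By (ii), we may replace the actual complex by the model with this $G$, with an error $O(\vp^\infty)$. By (\ref{taylor}), Lemma 3.3 applies to $1+z(G-1)$ for $|z|\leq c/(\vp r)$. By Cauchy's inequality, the heat kernels at $z=1$ and $z=0$, and their derivatives, differ by $O(\vp r)$. The same holds on $Y$.

Integrations over balls of radius $Cr$ cost only powers of $r$. Schur's test therefore bounds the operators (\ref{four}) by $C\vp r^m$, which is less than $\mu$.\qe

From now on
$$\kappa=\frac1{4n},\qquad t=\vp^{-2+\kappa}.$$
Let $\theta_t$ and $\theta'_t$ be the densities of $C$ and $C'$.

\bigskip
{\bf Lemma 3.5} {\it For the Quillen metrics of $C$ and $C'$, as $\vp\to0$,}
$$\log\|\sigma\|^2_{C,C'}=\int_X\theta_t-\int_Y\theta'_t+o(1).$$

\bp On cohomology, $A$ induces $j^*$, and the $L^2$-norms are quotient norms. For a class $x$, Lemma 3.4 gives $|Ax|\leq(1+\mu)|x|$ and $(1-\mu)|x|\leq|BAx|\leq(1+\mu)|Ax|$. Hence $\log|\sigma|^2_{L^2}=O(\mu)$.

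Fix a degree. Let $\lambda_1\leq\lambda_2\leq\cdots$ and $\lambda'_1\leq\lambda'_2\leq\cdots$ be the eigenvalues of $\Delta$ and $\Delta'$ on exact elements. We use the minimax principle in the form of [D]: $\lambda_k$ is the infimum, over $k$-dimensional spaces of exact elements $a$, of the supremum of $\|a\|^2/\|b\|^2$, where $b$ is the smallest primitive of $a$.

Let $\Lambda=\mu/\tau$, and let $\Pi$ be the spectral projection of $\Delta$ for $[0,\Lambda]$. On ${\rm im}\,\Pi$, the chain map $\Pi BA$ is $1+O(\mu)$. Suppose $\lambda_k\leq\Lambda$, and let $a$ lie in the span of the first $k$ exact eigenvectors. The map $A$ is injective on this span. If $db'=Aa$, then $(\Pi BA)^{-1}\Pi Bb'$ is a primitive of $a$. Therefore
$$\|b'\|\geq(1-C\mu)\lambda_k^{-1/2}\|a\|\geq(1-C'\mu)\lambda_k^{-1/2}\|Aa\|,$$
and $\lambda'_k\leq(1+C\mu)\lambda_k$. Exchanging $A$ and $B$, we conclude that
\begin{equation}\label{eig}
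\lambda_k/\lambda'_k=1+O(\mu)\qquad\hbox{whenever }\min(\lambda_k,\lambda_k')\leq\Lambda/2.
\end{equation}

Put $E_1(x)=\int_x^\infty e^{-u}du/u$. Splitting the Mellin transform at $t$ gives
\begin{equation}\label{mellin}
\zeta_C'(0)=\int_X\theta_t-(\log t-\Gamma'(1)){\rm Tr_s}[{\sf N}|_{\ker\Delta}]
+{\rm Tr_s}\big[{\sf N}E_1(t\Delta)|_{(\ker\Delta)^\perp}\big].
\end{equation}
The middle term is the same for $C$ and $C'$. The last term is a signed sum of the $E_1(t\lambda_k)$ over all degrees, since $d$ pairs coexact with exact eigenvectors.

The operator $\Delta'$ is $\vp^2$ times a fixed Laplacian on $Y$. By (\ref{eig}) and Weyl's bound, the indices occurring in (\ref{eig}) contribute to the difference of the last terms at most
$$C\mu\,{\rm Tr}\,e^{-t\Delta'/2}\leq C\mu\vp^{-\kappa l}\to0.$$
The other indices contribute at most $Ce^{-(t-1)\Lambda/2}({\rm Tr}\,e^{-\Delta}+{\rm Tr}\,e^{-\Delta'})$. This is $O(\vp^\infty)$, because the traces are $O(\vp^{-2n})$ and $t\Lambda\geq\vp^{-1}$.\qe

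\noindent{\bf d) Small times and the proof of Theorem 3.1}

\bigskip
By Lemmas 2.5 and 3.5,
\begin{equation}\label{dens}
\df(\xi)=\int_X\Theta+\int_Y\Theta'+o(1).
\end{equation}
Here $\Theta$ is the sum of $\theta_t$, of $\Td(TX)T(\xi)$, and of local forms in the deformed data. Likewise $\Theta'$ is the sum of $-\theta'_t$ and of local forms. We represent $T(\xi)$ by (T4).

In (II), we integrate the terms of $\Theta$ other than $\theta_t$ along the fibres of $\pi$ and include them in $\Theta'$. They become local forms in the deformed metrics on $TY,N,\eta$. For the term containing $T(\xi)$, this holds because $\tilde e(s)$ comes from a fixed $U(n-l)$-equivariant current on $F$ by the Chern--Weil construction.

In (I), we subtract from $\Theta$ the same expression for $\xi''$. Its integral is $o(1)$, by $\df(\xi'')=0$, Lemma 2.5, (\ref{mellin}) and $\Delta''\geq1$.

Put $\rho=\vp^{\kappa/4}$ and $r=\rho/\vp$. Then $r/\sqrt t=\vp^{-\kappa/4}$. By Lemma 3.3(ii), $\theta_t(x)$ is determined up to $O(\vp^\infty)$ by the data on a ball about $x$ of radius any fixed multiple of $r$. In particular, in (I) we now have $\Theta=O(\vp^\infty)$ at background distance $\geq\rho/2$ from $Y$.

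We next distribute (\ref{dens}) over the points of $Y$. Let $d_0(x,y)$ be the background distance from $x$ to $y$ in (I), and from $\pi(x)$ to $y$ in (II). Fix a smooth $\chi\geq0$ which is positive on $[0,1)$ and zero on $[1,\infty)$. Set
$$\chi_y(x)=\rho^{-2l}\chi(d_0(x,y)^2/\rho^2),\qquad I(x)=\int_Y\chi_y(x)\,d\upsilon_Y(y).$$
For small $\vp$, the function $I$ is bounded above, and is at least a universal $c_1>0$ wherever $d_0(x,Y)\leq\rho/2$. Put $\psi_y=\chi_y\cdot\nu(I)$, where $\nu$ is a fixed smooth function equal to $1/x$ for $x\geq c_1$. Then
\begin{equation}\label{distr}
\df(\xi)=\int_Y\Big(\int_X\psi_y\Theta+\int_Y\psi_y\Theta'\Big)d\upsilon_Y(y)+o(1).
\end{equation}

Fix $k$ with $k\kappa/4>2n$. We expand the inner integrals in the rescaled chart $\phi_y$.

Apply (\ref{taylor}) on a region $|w|\leq Cr$, and cut off its terms. By Lemma 3.3(iii) and Cauchy's inequality, dropping the remainder changes $\theta_t$ by $O(\rho^k\log t)$. Moreover, the density $\theta_t$ of $1+\sum_iz_iH_i$ is holomorphic on the polydisc $|z_i|\leq c/\rho$, and is $O(\log t)$ there. At the bounded values $z_i=m_i$, it therefore differs from its Taylor polynomial of degree $k$ by $O(\rho^k\log t)$. So, up to this error, $\theta_t(x)$ is a polynomial in the jet at $y$. The degree of the polynomial and the order of the jet are bounded independently of $\vp$. Its coefficients depend only on $\vp$ and on the position of $x$ in the model. The same argument applies to $\theta'_t$.

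Taylor's formula gives approximations of the same kind, with error $O(\rho^k)$, for the local forms and for $\rho^{2l}\psi_y$. In (I), the term containing $\log|s|^2_\vp$ is treated in the same way, after separating the fixed integrable function $\log|w_n|^2$. The integral of $|\psi_y|$ for the deformed volume is $O(\vp^{-2n})$, and $\rho^k\vp^{-2n}\log t\to0$.

Thus there are polynomials $q_\vp$, independent of the data and lying in a fixed finite dimensional space ${\cal P}$, such that (\ref{distr}) becomes
$$\df(\xi)=\lim_{\vp\to0}\int_Yq_\vp(\phi_y)\,d\upsilon_Y(y).$$
Each $q\in{\cal P}$ defines a function $\int_Yq(\phi_y)d\upsilon_Y$ on the set of all data with systems of charts. These functions form a finite dimensional vector space, and such a space is closed under pointwise limits. Hence $\df$ belongs to it. This proves Theorem 3.1.\qe

\section{The proof of Theorem 1.2}

{\bf Lemma 4.1} {\it The defect vanishes in situations {\rm(I)} and {\rm(II)}.}

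\bigskip
\bp Consider (II). Any two charts at $y$ extend to continuous families near $y$. Using either family on smaller and smaller neighborhoods of $y$ in Theorem 3.1, we see that $q$ takes the same value in both charts. Every jet occurs on a compact manifold. So $q\,d\upsilon_Y$ is a local form in the metrics of $TY$, $N$ and $\eta$. Its integral is $\df(\xi)$, which is independent of these metrics. If $Y$ is projective, so is $X$, and the integral vanishes by (\ref{BL}). By Corollary 2.3 it always vanishes.

Consider (I). Blow up $X\times\C$ along $Y\times\{0\}$, and pull back $E$. Near the strict transform of $Y\times\C$ we obtain a smooth family, indexed by $a\in\C$, of germs of type (I). For $a\neq0$ this is the germ of the given datum. For $a=0$ it is the germ of $Y\subset\P(N\oplus\O)$ with the bundle $\pi^*\eta$.

Choose background metrics near $Y$ and systems of charts which depend smoothly on $a$. For each $a$, extend the metrics to the corresponding compact manifold. The integral in Theorem 3.1 involves only jets along $Y$, so it is continuous in $a$. It equals $\df(\xi)$ for $a\neq0$. It is zero for $a=0$, since that datum is also of type (II).\qe

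{\bf Lemma 4.2} {\it Let $\xi$ be any resolution as in Section 1, and let $D\subset X$ be a smooth divisor transverse to $Y$. Then}
\begin{equation}\label{restr}
\df(\xi|_D)=\df(\xi)-\df(\xi\otimes\O(-D)).
\end{equation}

\bp Put $Z=D\cap Y$ and $L=\O(D)$. The sequence $0\to\xi\otimes L^{-1}\to\xi\to\xi|_D\to0$ resolves the sequence $0\to\eta\otimes L^{-1}\to\eta\to\eta|_Z\to0$. Up to sign, this gives
$$\sigma(\xi)\,\sigma(\xi\otimes L^{-1})^{-1}\,\sigma_{Z/Y}(\eta)=\sigma_{D/X}(\xi)\,\sigma(\xi|_D).$$
The subscripts refer to situation (I), and $\sigma_{D/X}(\xi)$ is the alternating product over the $\xi_i$. By Lemma 4.1, it suffices to prove that
\begin{equation}\label{five}
\Ba(\xi)-\Ba(\xi\otimes L^{-1})+\Ba_{Z/Y}(\eta)-\Ba_{D/X}(\xi)-\Ba(\xi|_D)=0.
\end{equation}

Choose a metric on $L$, and give all normal bundles the metrics restricted from $N$ or $L$. Let $s$ be the canonical section of $L$, and write
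$$T=T(\xi),\quad c=c_1(L),\quad U=\Td^{-1}(L),\quad\ell=\log|s|^2,\quad M=\Td^{-1}(N)\ch(\eta).$$
Then $1-\ch(L^{-1})=cU$ and $dd^c\ell=\delta_D-c$. The terms of (\ref{five}) containing the $R$-genus cancel by (\ref{ddc}). By (T1) and transversality we may integrate by parts in products of $T$ and $\ell$. This gives
\begin{align*}
\int_X\Td(TX)U\big(cT-\ell\,\ch(\xi)\big)&=\int_D\Td(TX)UT-\int_Y\Td(TX)UM\ell,\\
\int_D\big(\Td(TX)U-\Td(TD)\big)T&=\int_ZUM\Tt_{D/X}-\int_DU\ch(\xi)\Tt_{D/X},\\
\int_Y\big(\Td(TX)M-\Td(TY)\ch(\eta)\big)U\ell&=\int_ZUM\Tt_{Y/X}-\int_YUMc\,\Tt_{Y/X}.
\end{align*}
With (T2) and (T4), these identities reduce the left side of (\ref{five}) to
$$\int_ZUM\Big(\Tt_{Y/X}+\Tt_{Z/Y}\Td(N)-\Tt_{D/X}-\Tt_{Z/D}\Td(L)\Big).$$
The sum of the first two terms in the bracket is the Bott--Chern Todd class of
$$0\to TZ\to TX|_Z\to(N\oplus L)|_Z\to0.$$
So is the sum of the last two, taken with positive signs. Hence the integral vanishes.\qe

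In particular, $\df(\xi|_D)$ depends only on the linear equivalence class of the transverse divisor $D$.

\bigskip
{\bf Lemma 4.3} {\it The defect of an acyclic complex of vector bundles is zero. So is the defect of every resolution of $j_*\eta$, when $j$ is the embedding $Y=\P(\O)\to\P(N\oplus\O)$.}

\bigskip
\bp Let $0\to\alpha\to\xi\to\xi'\to0$ be an exact sequence of complexes of vector bundles, where $\alpha$ is acyclic and $\xi'$ is a resolution. On $X\times\P^1$ form $(\xi\oplus\alpha(1))/\alpha$, using a section of $\O(1)$ which vanishes at $\infty$. It resolves the pull-back of $\eta$ to $Y\times\P^1$. It restricts to $\xi$ at $0$ and to $\xi'\oplus\alpha$ at $\infty$. By Lemma 4.2,
\begin{equation}\label{add}
\df(\xi)=\df(\xi')+\df(\alpha).
\end{equation}
An acyclic complex is a successive extension of shifted complexes $E\stackrel1\to E$, whose defects are zero. This proves the first assertion.

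Now let $X=\P(N\oplus\O)$, and let $\xi^1,\xi^2$ be two resolutions of $j_*\eta$. A coherent sheaf ${\cal F}$ on $X$ which is flat over $Y$ is a quotient of the vector bundle $\pi^*\pi_*({\cal F}(k))(-k)$ for large $k$, and the kernel is again flat over $Y$. The sheaf $j_*\eta$ is flat over $Y$.

Choose a vector bundle $\xi_0$ mapping onto the fibre product of $\xi^1_0$ and $\xi^2_0$ over $j_*\eta$. The kernel of $\xi_0\to j_*\eta$ maps onto the direct sum of the corresponding kernels for $\xi^1$ and $\xi^2$. Choose $\xi_1$ mapping onto its fibre product with $\xi^1_1\oplus\xi^2_1$ over that sum, and continue. All these sheaves are flat over $Y$, and the process can be stopped by the syzygy theorem. We obtain a resolution $\xi$ mapping onto both $\xi^1$ and $\xi^2$. By (\ref{add}), $\df(\xi^1)=\df(\xi^2)$. Take for $\xi^2$ the Koszul resolution and apply Lemma 4.1.\qe

{\bf Proof of Theorem 1.2.} Let $W$ be the blow-up of $X\times\P^1$ along $Y\times\{\infty\}$, and let $b:W\to X$ be the projection. The fibre over $0$ is $X$. The fibre over $\infty$ is $X_1+X_2$, where $X_1=\P(N\oplus\O)$ and $X_2$ is the blow-up of $X$ along $Y$. The strict transform $Y\times\P^1\subset W$ is transverse to $X$ and $X_1$, and is disjoint from $X_2$.

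We extend $\xi$ to $W$. This can be done by the Grassmannian graph construction ([BGS3, Sect.4]); we use Deligne's d\'ecalage. Let ${\cal I}=\O(-X_1-X_2)$, and set
$$\tilde\xi_i=\{x\in{\cal I}^{-i}b^*\xi_i:\ vx\in{\cal I}^{1-i}b^*\xi_{i-1}\}.$$
Away from the fibre over $\infty$ this is $b^*\xi$. Locally on $X$, the complex $\xi$ is a direct sum of shifted complexes $\O\stackrel1\to\O$ and of copies of the Koszul complex of equations $z$ of $Y$. Let $e_1,e_2$ be local equations of $X_1,X_2$, and write $z=e_1z'$. At each point, either $e_2$ or some component of $z'$ is a unit.

In the first case, the construction turns the Koszul complex of $z$ into that of $z'$, and $z'$ defines $Y\times\P^1$. In the second case, the Koszul complex of $z$ is a sum of shifted complexes $\O\stackrel{e_1}\to\O$. The construction turns each of these, and each $\O\stackrel1\to\O$, into an isomorphism of line bundles. Hence $\tilde\xi$ is a complex of vector bundles resolving the pull-back of $\eta$ to $Y\times\P^1$.

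Since $\O(X)\cong\O(X_1+X_2)$, three applications of (\ref{restr}) on $W$ give
\begin{align*}
\df(\xi)&=\df(\tilde\xi)-\df\big(\tilde\xi(-X_1-X_2)\big)\\
&=\df(\tilde\xi|_{X_1})+\df\big(\tilde\xi(-X_1)|_{X_2}\big).
\end{align*}
The first complex in the last line resolves $\eta$ on the zero section of $\P(N\oplus\O)$. The second is acyclic. Both defects vanish by Lemma 4.3. Thus $\df(\xi)=0$, which is the assertion of the theorem.\qe

\centerline{\bf References}

\bigskip
\noindent[AH] S. Alexakis and K. Hirachi, Integral K\"ahler invariants and the Bergman kernel asymptotics for line bundles, arXiv:1501.02463.

\noindent[Be] R. J. Berman, Tunneling, the Quillen metric and analytic torsion for high powers of a holomorphic line bundle, arXiv:1106.2965.

\noindent[Bis1] J.-M. Bismut, A local index theorem for non K\"ahler manifolds, {\it Math. Ann.} 284 (1989), 681--699.

\noindent[Bis2] J.-M. Bismut, Superconnection currents and complex immersions, {\it Invent. Math.} 99 (1990), 59--113.

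\noindent[Bis3] J.-M. Bismut, Holomorphic and de Rham torsion, {\it Compos. Math.} 140 (2004).

\noindent[Bis4] J.-M. Bismut, {\it Hypoelliptic Laplacian and Bott--Chern Cohomology}, Progress in Math. 305, Birkh\"auser, 2013.

\noindent[BGS1] J.-M. Bismut, H. Gillet and C. Soul\'e, Analytic torsion and holomorphic determinant bundles I, II, III, {\it Comm. Math. Phys.} 115 (1988).

\noindent[BGS2] J.-M. Bismut, H. Gillet and C. Soul\'e, Bott--Chern currents and complex immersions, {\it Duke Math. J.} 60 (1990), 255--284.

\noindent[BGS3] J.-M. Bismut, H. Gillet and C. Soul\'e, Complex immersions and Arakelov geometry, in {\it The Grothendieck Festschrift I}, Birkh\"auser, 1990.

\noindent[BL] J.-M. Bismut and G. Lebeau, Complex immersions and Quillen metrics, {\it Publ. Math. IHES} 74 (1991), 1--298.

\noindent[BSW] J.-M. Bismut, S. Shen and Z. Wei, Coherent sheaves, superconnections, and RRG, arXiv:2102.08129.

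\noindent[Bo] J.-B. Bost, Analytic torsion of projective spaces and compatibility with immersions of Quillen metrics, {\it Int. Math. Res. Not.} 1998, No.8, 427--435.

\noindent[BFL] J. I. Burgos Gil, G. Freixas i Montplet and R. Li\c tcanu, Generalized holomorphic analytic torsion, arXiv:1011.3702.

\noindent[D] J. Dodziuk, Eigenvalues of the Laplacian on forms, {\it Proc. Amer. Math. Soc.} 85 (1982), 437--443.

\noindent[F] H. Feng, Holomorphic equivariant cohomology via a transversal holomorphic vector field, arXiv preprint, April 2003.

\noindent[FP] R. Ferreiro P\'erez, Local anomalies, local equivariant cohomology and the variational bicomplex, arXiv:math-ph/0607005.

\noindent[G] P. B. Gilkey, {\it Invariance Theory, the Heat Equation, and the Atiyah--Singer Index Theorem}, 2nd ed., CRC Press, 1995.

\noindent[GS] H. Gillet and C. Soul\'e, An arithmetic Riemann--Roch theorem, {\it Invent. Math.} 110 (1992), 473--543.

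\noindent[K] A. Khoroshkin, Characteristic classes of flags of foliations and Lie algebra cohomology, arXiv:1303.1889.

\noindent[Wa] R. M. Wald, On identically closed forms locally constructed from a field, {\it J. Math. Phys.} 31 (1990), 2378--2384.

\noindent[Wi] B. R. Williams, The local cohomology of vector fields, arXiv:2405.05174.

\end{document}
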